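\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\begin{document}

\title[Closed geodesics on exotic spheres]{Return maps and exotic spheres
without metrics all of whose geodesics are closed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a homotopy sphere of odd dimension $n\ge 7$ that carries a
Riemannian metric all of whose geodesics are closed has order dividing $8$ in
the group of homotopy spheres, and order at most $2$ if it bounds a
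parallelizable manifold. It is enough that the geodesics through one point are
simple closed curves of the same length. Hence such metrics do not exist on the
Gromoll-Meyer sphere, on $26$ of the $27$ oriented exotic $7$-spheres, or on
any exotic sphere of dimension $13$ or $29$.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric on a closed manifold is called a {\em Besse metric} if all
of its geodesics are closed. It is called an {\em $SC^p$-metric} if the
geodesics through a point $p$ are simple closed geodesics of a common length.
By the Bott-Samelson theorem, a simply connected manifold with such a metric
has the cohomology ring of a compact rank one symmetric space. Cohomology does
not see the differentiable structure, and the problem of which exotic spheres
carry these metrics goes back to the book \cite{besse}.

For the pointed problem there are positive results. Weinstein
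\cite[Appendix C]{besse} showed that every twisted sphere has a metric that is
{\em wiedersehen} at a point, that is, the cut locus of this point is a single
point. Explicit metrics of this kind are given in \cite{duran,speranca}. Their
geodesics return to the starting point, though in general with a new direction.
B\'erard-Bergery \cite{berard-bergery} found exotic spheres on which they can
be made to close up, and which therefore have $SC^p$-metrics.

In the other direction, a sphere that is wiedersehen at every point is round
\cite[Appendices D and E]{besse}. Radeschi and Wilking \cite{radeschi-wilking}
proved that all prime geodesics of a Besse metric on a topological $n$-sphere,
$n\ge4$, have the same length. As far as we know, however, no exotic sphere has
been shown to have no Besse metric, or no $SC^p$-metric. For comparison,
positive sectional curvature has recently been constructed on all homotopy
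spheres of dimensions $7$ and $13$ (\cite{he-liu-yau,chen-deng-ni}).

In this paper we give such obstructions in odd dimensions $n\ge7$. A homotopy
sphere with a Besse metric or an $SC^p$-metric has order dividing $8$, and
order at most $2$ if it bounds a parallelizable manifold
(Theorem~\ref{main}). This excludes all exotic spheres of dimensions $13$ and
$29$. In each dimension $4k-1$ it excludes all but one of the exotic spheres
that bound parallelizable manifolds: $26$ of the $27$ oriented exotic
$7$-spheres, among them the Gromoll-Meyer sphere, $990$ of the $991$ in
dimension $11$, and so on. Let us comment on the method and on its limits:

\begin{itemize}

\item
The key idea is taken from Abresch, Dur\'an, P\"uttmann, and Rigas
\cite{adpr}, who detect exotic involutions from the fact that conjugation by
the antipodal map inverts the gluing map of a wiedersehen metric. The same fact
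shows that the return map of a wiedersehen metric represents twice the
underlying sphere (Section~\ref{sec-return}). We prove a version of this
formula that assumes nothing about the cut locus.

\item
Without a wiedersehen point there is no gluing map. Its place is taken by the
energy of the paths from $p$ to $q$, regarded as a family of functions
parametrized by $q$. In Section~\ref{sec-family} we complete this family so
that the geodesics fill out a {\em standard} sphere in its critical locus. Path
spaces were used earlier to restrict exotic spheres under curvature hypotheses
(\cite{weiss,grove-wilhelm}).

\item
The two spheres are compared in framed bordism in Section~\ref{sec-transfer}.
This step follows the use of generating functions by Abouzaid,
\'Alvarez-Gavela, Courte, and Kragh \cite{aack}, who show that normal
invariants of nearby Lagrangians are $2$-torsion. It goes back to
\cite{waldhausen,bokstedt-waldhausen}; see also \cite{abouzaid}.

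\item
Framed bordism does not detect exotic $7$-spheres. For these we compute a
signature in Section~\ref{sec-signature}, by adapting the duality for
difference functions that is known in Legendrian topology (\cite{ees,bst}).

\item
We do not settle whether some exotic sphere has a Besse metric. The argument
says nothing in even dimensions, and it leaves elements of small $2$-power
order in odd dimensions.

\end{itemize}

\subsection*{Preliminaries}

We write the group $\Theta_n$ of oriented homotopy $n$-spheres additively, and
we use the following facts from \cite{kervaire-milnor}. Every
$\Sigma\in\Theta_n$ has a stable framing $\tau$. The framed bordism class
$[\Sigma,\tau]\in\pi_n^S$ lies in the image of the $J$-homomorphism if and only
if $\Sigma$ belongs to the subgroup $bP_{n+1}$ of boundaries of parallelizable
manifolds. This subgroup has order at most $2$ if $n\equiv1\bmod4$. It is
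cyclic of even order if $n=4k-1\ge7$, and then a homotopy sphere that bounds a
stably framed manifold of signature zero is standard. We have
$\Theta_7=bP_8\cong\Z_{28}$, $\Theta_{11}=bP_{12}\cong\Z_{992}$, and
$\Theta_{13}\cong\Theta_{29}\cong\Z_3$ (see \cite{iwx}).

A closed stably framed manifold $(M^{4k-1},\tau)$ bounds a compact oriented
manifold $W$, and $\tau$ defines Pontryagin classes in $H^*(W,M)$. The
{\em signature defect}
\begin{gather*}
 \delta(M,\tau)=\langle L_k(W,\tau),[W,M]\rangle-\sign W\in\Q
\end{gather*}
does not depend on $W$, by the signature theorem.

A {\em family of functions} over a compact manifold $B$ consists of a smooth
bundle $Y\to B$, whose fiber is a compact manifold with boundary, and a smooth
function $f:Y\to\R$. We require that on each fiber $f$ attains its maximum
exactly along the boundary, and that this maximum is a regular value, the same
for all fibers. We also require that the vertical differential $d^vf$ is
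transverse to the zero section. Its zero set $L$, the {\em critical locus}, is
then a manifold of the same dimension as $B$. The derivative of $d^vf$
identifies the normal bundle of $L$ with the vertical tangent bundle $T^v$.
Therefore $TL$ is stably isomorphic to the pullback of $TB$, and a stable
framing $\tau$ of $B$ induces a stable framing $\tau_L$ of $L$.

At a point $x\in L$ over $q\in B$, the differential of $f$ is the pullback of a
covector $\omega(x)\in T_q^*B$. A {\em chord} is a pair $(x,y)$ of distinct
points of $L$ in the same fiber with $\omega(x)=\omega(y)$. Thus the chords are
the critical points, off the diagonal, of the {\em difference function}
\begin{gather*}
 \Delta:Y\times_BY\to\R,\qquad \Delta(x,y)=f(x)-f(y).
\end{gather*}

We quote four results about smooth bundles with compact fibers.

\begin{itemize}

\item[(A)]
The Becker-Gottlieb transfer of $Y\to B$, followed by the map from $Y$ to a
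point, is a stable cohomotopy class $\tr(Y)\in\pi^0(B_+)$. It is the trace of
the identity of the fiberwise suspension spectrum of $Y_+$, in the homotopy
category of spectra over $B$. It is represented by the zero set of any
vertical vector field that is transverse to zero and points outwards along the
boundary (\cite{becker-gottlieb,brumfiel-madsen,may-sigurdsson}). So for a
family of functions over a closed stably framed manifold,
$[L,\tau_L]=\langle\tr(Y),[B,\tau]\rangle$.

\item[(B)]
If the fibers have free integral homology, the unit map $QS^0\to K(\Z)$ takes
$\tr(Y)$ to the alternating sum of the local systems $H_i(Y_q;\Z)$
(\cite{dww}). The unit map is injective on $\im J\subset\pi^S_{4k-1}$
(\cite{quillen}).

\item[(C)]
If $B$ is simply connected, $Y$ has a higher torsion class in $H^{4j}(B;\R)$,
$j\ge1$, which vanishes for trivial bundles. Attaching a handle to each fiber,
with core disks forming a vector bundle $\xi$, changes this class by a nonzero
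constant times the degree $4j$ part of $\mathrm{ch}(\xi\otimes\mathbb C)$
(\cite{igusa-axioms}).

\item[(D)]
Let $n$ be odd, and let $M$ be a closed $2n$-connected manifold whose dimension
is large compared with $n$. Then the concordance group $\mathcal C(M)$ has
$\pi_{n-1}\mathcal C(M)\otimes\Q=0$. Indeed, in this range $\mathcal C(M)$ has
the homotopy groups of the concordance group of a disk
(\cite{blr,igusa-stability}), and these vanish rationally in even degrees
(\cite{farrell-hsiang}).

\end{itemize}

\section{Return maps and short loops}\label{sec-return}

Let us first look at a metric on $\Sigma\in\Theta_n$ for which the cut locus of
$p$ is a point $p'$. The geodesic that leaves $p$ with unit velocity $v$
reaches $p'$ with some velocity $-\sigma(v)$. After identifying both unit
spheres suitably with $S^{n-1}$, the map $\sigma$ is a gluing diffeomorphism
for $\Sigma$. If $\alpha$ denotes the antipodal map, the geodesic comes back to
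$p$ with velocity
\begin{gather*}
 \alpha\sigma^{-1}\alpha\sigma(v).
\end{gather*}
For Dur\'an's metric on the Gromoll-Meyer sphere this return map is $\sigma^2$,
by the relation $\alpha\sigma=\sigma^{-1}\alpha$ of \cite{adpr}. For any odd
$n$ the map $\alpha$ reverses orientation, so conjugation by $\alpha$ reverses
the orientation of a twisted sphere. Hence the return map represents $2\Sigma$,
and the geodesics can only be closed if $2\Sigma=0$. Most of this conclusion
holds for arbitrary metrics:

\begin{theorem}\label{main}
Let $\Sigma$ be a homotopy sphere of odd dimension $n\ge7$ that carries a Besse
metric or an $SC^p$-metric. Then the following hold.
\begin{enumerate}
\item $4\Sigma\in bP_{n+1}$.
\item If $n\equiv3\bmod4$, then $4\Sigma=0$.
\item If $\Sigma\in bP_{n+1}$, then $2\Sigma=0$.
\end{enumerate}
In particular $8\Sigma=0$, and $\Sigma$ is diffeomorphic to $S^n$ if $n=13$ or
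$n=29$.
\end{theorem}

For the rest of the paper we fix such a metric. In the Besse case we let $p$ be
any point, and we let $\ell$ be the common length of the prime geodesics, which
exists by \cite{radeschi-wilking}. In the $SC^p$ case $\ell$ is the length of
the geodesics through $p$. Choose $t_0>0$ smaller than the injectivity radius
of $\Sigma$, so that $t_0<\ell/2$. Since the geodesics through $p$ are closed,
\begin{gather}\label{closed}
 \exp_p\bigl((\ell-t)v\bigr)=\exp_p\bigl(t\,\alpha(v)\bigr)
 \qquad\text{for $|v|=1$ and $0\le t\le t_0$}.
\end{gather}
Put $c_0=(\ell-t_0)^2$ and $r(q)=\dist(p,q)$.

We use broken geodesics as in \cite[\S16]{milnor}. For $q\in\Sigma$ and
$x=(x_1,\dots,x_N)\in\Sigma^N$, set $x_0=p$, $x_{N+1}=q$, and
\begin{gather*}
 E(q,x)=(N+1)\sum_{i=0}^N\dist(x_i,x_{i+1})^2,\qquad
 X_q(c)=\{x\mid E(q,x)\le c\}.
\end{gather*}
We take $N$ so large that, wherever $E<\ell^2+2$, consecutive vertices are
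closer than $t_0$. There $E$ is smooth. The critical points of $E(q,\cdot)$ are
the evenly subdivided geodesics from $p$ to $q$, with their usual index and
nullity, and the critical value is the square of the length.

By \eqref{closed}, $\ell^2$ is a regular value of $E(q,\cdot)$ if $q\ne p$, and
$c_0$ is a regular value if $r(q)\neq t_0$. If $0<r(q)<t_0$, there is exactly
one critical point between these two levels. Its value is $(\ell-r(q))^2$. It
is nondegenerate, because \eqref{closed} shows that $\exp_p$ is a local
diffeomorphism at the vectors of length in $[\ell-t_0,\ell)$.

\begin{lemma}\label{short}
The manifold $X_q(c_0)$ is contractible if $r(q)<t_0$. Every unit speed
geodesic from $p$ has exactly $n-1$ conjugate points in $(0,\ell)$, counted
with multiplicity.
\end{lemma}

\begin{proof}
The manifolds $X_q(c_0)$ form a bundle over the ball $r<t_0$, so for the first
claim we may take $q=p$. In the $SC^p$ case the only critical point in
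$X_p(c_0)$ is the constant loop, and $X_p(c_0)$ is a disk. In the Besse case
let $p$ vary. Since \eqref{closed} holds at every point, the manifolds
$X_p(c_0)$ form a bundle over $\Sigma$. Its total space consists of the closed
broken geodesics of energy at most $c_0$. All nonconstant closed geodesics have
length at least $\ell$, so this space deformation retracts onto the section of
constant loops. Hence the fiber is contractible.

Let $\lambda$ be the number of conjugate points along the geodesic with initial
velocity $v$, and let $q=\exp_p((\ell-t)v)$ with $0<t<t_0$. Then $X_q(\ell^2)$
is obtained from $X_q(c_0)$ by attaching one handle of index $\lambda$, and so
$X_q(\ell^2)\simeq S^\lambda$. These manifolds form a bundle over
$\Sigma\smallsetminus\{p\}$. Therefore $\lambda$ does not depend on $v$. The
time $\ell$ is conjugate with multiplicity $n-1$, so all longer geodesics from
$p$ have index at least $\lambda+n-1$. Choosing $q$ to be a regular value of
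$\exp_p$, we see that $\Omega S^n$ is obtained from $S^\lambda$ by attaching
cells of dimension at least $\lambda+n-1$. Thus $\lambda=n-1$.
\end{proof}

\section{A family of functions over $\Sigma$}\label{sec-family}

The manifolds $X_q(\ell^2)$ do not form a bundle at $q=p$. We repair this by
suspending them and then continuing their highest critical point across a small
ball about $p$. In the Besse case the closed geodesics need not be simple, so
there can be further critical points over this ball. The steep function $h$
below serves to control the resulting chords.

Fix an integer $s\ge n+3$ with $2n+s\equiv0\bmod8$, and put $m=s+n-1$. Both $s$
and $m$ are even, and $m\ge2n+2$.

\begin{theorem}\label{family}
For every sufficiently large $d$ there is a family of functions $(Y,f)$ over
$\Sigma$ with the following properties.
\begin{enumerate}
\item The fiber $F$ is the total space of a linear $D^{d-m}$-bundle over $S^m$.
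\item The critical locus is a disjoint union $S\sqcup A_0\sqcup A_1$. Here $S$
is diffeomorphic to the standard $n$-sphere, and $A_0,A_1$ are sections. For
every stable framing $\tau$ of $\Sigma$ we have $(A_0,\tau_L)=(\Sigma,\tau)$
and $(A_1,\tau_L)=-(\Sigma,\tau)$.
\item No chord has $\Delta=0$. At a chord with $\Delta>0$, the Hessian of
$\Delta$ is either nondegenerate of index $d+1$, or it has index at least
$d+n$.
\end{enumerate}
\end{theorem}

We begin with the suspension. Put $a=d-s$, embed $\Sigma^N$ in $S^a$, and
identify a tubular neighborhood with the normal bundle. Let $\theta$ be a
smooth nondecreasing function with $\theta(t)=t$ for $t\le\ell^2+\frac12$ that
is constant for $t\ge\ell^2+1$. On a normal vector $w$ at $x$, put
$\hat E(q,w)=\theta(E(q,x)+|w|^2)$. This extends by a constant to a smooth
function $\hat E$ on $\Sigma\times S^a$. Consider
\begin{gather*}
 f(q,w,z)=\hat E(q,w)-|z|^2,\qquad (w,z)\in S^a\times\R^s,
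\end{gather*}
on the compact set where $-1\le f\le\ell^2$. For each $q$, the level $f=-1$ is
identified with $S^a\times S^{s-1}$ by $(w,z/|z|)$. Along this level we glue in
$D^{a+1}\times S^{s-1}$. We extend $f$ over this piece by a Morse function that
does not depend on $q$ and has two critical points, of indices $0$ and $s-1$
and values $-3$ and $-2$. These points give the sections $A_0$ and $A_1$. Their
Hessians are constant, with determinants of signs $+$ and $-$, so their
framings are as stated.

For $0<c\le\ell^2$, let $Y_q(c)$ be the part $f\le c$ of the resulting
$d$-dimensional fiber over $q$. Apart from $A_0$ and $A_1$, its critical points
are those of $E(q,\cdot)$ in $X_q(c)$, with the index raised by $s$. By
Lemma~\ref{short},
\begin{gather}\label{index}
 \text{index}+\text{nullity}\le m
 \quad\text{at every critical point with $f<\ell^2$}.
\end{gather}
The vertical differential is transverse to zero. Indeed,
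$\partial E/\partial x_i$ depends only on $x_{i-1},x_i,x_{i+1}$, and its
derivative with respect to $x_{i+1}$ is invertible. So the derivative of $d^vE$
with respect to $(x_2,\dots,x_N,q)$ is block triangular and invertible. This
also shows that the initial vector $u\in T_p\Sigma$ of the geodesic is a
coordinate on the geodesic part of the critical locus.

For a regular value $c$, the manifold $Y_q(c)$ has the homotopy type of
\begin{gather*}
 (D^{a+1}\times S^{s-1})\cup(X_q(c)\times D^s),
\end{gather*}
that is, of the join $X_q(c)*S^{s-1}$. Hence $Y_q(c_0)$ is contractible for
$r(q)<t_0$. By \eqref{index} it has a handle decomposition with indices at most
$m$. For large $d$ its boundary is therefore simply connected, and it is a disk
by the h-cobordism theorem.

Let $0<\varepsilon<t_0/2$, and let $D$ be the closed ball $r\le\varepsilon$.
The disks $Y_q(c_0)$ form a trivial bundle over $D$. The manifolds
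$Y_q(\ell^2)$ form a trivial bundle over the contractible space
$\Sigma\smallsetminus\{p\}$. For $q$ near $\partial D$, the part
$c_0\le f\le\ell^2$ is an elementary cobordism of index $m$. By the
parametrized Morse lemma, this cobordism and its function are determined by the
critical value $(\ell-r(q))^2$ and by a family of attaching embeddings
\begin{gather*}
 \varphi_q:S(\xi_q)\times D(\zeta_q)\to\partial Y_q(c_0)\cong S^{d-1}.
\end{gather*}
Here $\xi$ and $\zeta$ are the negative and positive bundles of the Hessian.

\begin{lemma}\label{extend}
The bundles $\xi,\zeta$ and the embeddings $\varphi_q$ extend from a collar of
$\partial D$ over all of $D$.
\end{lemma}

\begin{proof}
We first show that $\xi$ is trivial on $\partial D\cong S^{n-1}$. Its rank
exceeds $n-1$, so it suffices to consider its class in $\pi_{n-1}(BO)$. If
$n\equiv7\bmod8$, this group is zero. If $n\equiv3\bmod8$, it is $\Z_2$, and
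the $J$-homomorphism is injective on it \cite{adams}. The fiberwise one-point
compactification of $\xi$ is fiber homotopy equivalent to the bundle of the
$Y_q(\ell^2)$, since $Y_q(c_0)$ is contractible. That bundle is trivial, so
$\xi$ is trivial. If $n\equiv1\bmod4$, the group is $\Z$ and is detected by the
Chern character. The handles are attached to a trivial bundle and produce a
trivial bundle, so $\xi$ is trivial by (C).

For large $d$, the space $\Emb(S^{m-1},S^{d-1})$ is $(n-1)$-connected by
general position. After an isotopy we may thus assume that the core of
$\varphi_q$ is independent of $q$. Up to isotopy, $\varphi_q$ is then an
isometry from $S^{m-1}\times\zeta_q$ to the normal bundle of this core. We
trivialize $\zeta$ by evaluating at a point of $S^{m-1}$, and we compare with a
fixed $\varphi_{q_0}$. This gives a map $S^{n-1}\times S^{m-1}\to O(d-m)$ that
is constant on $S^{n-1}\vee S^{m-1}$, and so an element of $\pi_{n+m-2}(O)$.
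This group is zero, because $n+m-2\equiv5\bmod8$. Hence the family $\varphi_q$
is isotopic to a constant family, and it extends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
We extend the critical value over $D$ as a smooth function $h(r)$. We require
that $h=(\ell-r)^2$ near $r=\varepsilon$, that
\begin{gather}\label{steep}
 h'(r)=-2\ell r/\varepsilon
 \qquad\text{as long as $2\ell r/\varepsilon\le2\ell-t_0$},
\end{gather}
and that $2\ell-t_0<-h'\le2\ell$ for larger $r$. As $t_0<\ell/2$, we have
$h(0)-h(\varepsilon)\le\frac{17}{16}\ell\varepsilon$, and so $c_0<h<\ell^2$.

Outside $D$ let $Y_q=Y_q(\ell^2)$. For $q\in D$ let $Y_q$ be the union of
$Y_q(c_0)$ and the elementary cobordism given by Lemma~\ref{extend}, with a
Morse function that runs from $c_0$ to $\ell^2$ and has critical value
$h(r(q))$. The two definitions agree near $\partial D$ and give a family of
functions $(Y,f)$. Its fiber is a $d$-disk with one handle of index $m$. For
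large $d$ this is a disk bundle over $S^m$, which proves (1).

Besides $A_0$ and $A_1$, the critical locus has two parts. The first consists
of the geodesics with initial vectors $|u|\le\ell-\varepsilon$. The second
consists of the new critical points, one over each point of $D$; we call it the
{\em cap}. In normal coordinates on $D$, equation \eqref{closed} says that the
two disks are glued along their boundaries by the antipodal map. This map is
linear, so their union $S$ is a standard sphere. This proves (2).

It remains to find the chords. If $x$ is the critical point of a unit speed
geodesic $c:[0,t]\to\Sigma$, the first variation formula gives
$\omega(x)=2t\langle\dot c(t),\cdot\rangle$. This covector determines the
geodesic. So no chord joins two geodesics, and $\omega(x)=0$ only for the
constant geodesic at $p$. On $A_0$ and $A_1$ we have $\omega=0$. The following
pairs $(x,y)$, all with $f(x)>f(y)$, are therefore the only chords up to order.

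\begin{itemize}

\item
$x\in A_1$ and $y\in A_0$. The index of $\Delta$ is $(s-1)+d\ge d+n$.

\item
$x$ is the constant geodesic and $y\in A_0\cup A_1$. Near $x$ the critical
points are nondegenerate of index $s$, and the critical value is $r(q)^2$. So
the chord is nondegenerate. Its index is $s+d$ if $y\in A_0$, and
$s+(d-s+1)=d+1$ if $y\in A_1$.

\item
$x$ lies in the cap and $f(y)<c_0$.

\end{itemize}

In the last case $|h'|=|\omega(y)|\le2(\ell-t_0)$, so the chord lies over the
region \eqref{steep}. Use normal coordinates on $D$, in which $h$ has Hessian
$-2\ell/\varepsilon$ times the identity on that region. Near $x$, choose fiber
coordinates in which $f=h+Q$, with a constant quadratic form $Q$ of index $m$.
The point $y$ belongs to a compact part of the original family that does not
depend on $\varepsilon$. In finitely many fixed charts the second derivatives
of $f$ at $y$ are thus bounded by a constant $C$. By \eqref{index} and
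compactness, the largest $d-m$ eigenvalues of the vertical Hessian at $y$ are
at least some $\kappa>0$. Neither $C$ nor $\kappa$ depends on $\varepsilon$.

Let $\dot q$ be arbitrary, let $\dot x$ lie in the negative space of $Q$, and
let $\dot y$ lie in the span of eigenvectors for these $d-m$ eigenvalues. The
Hessian of $\Delta$ on $(\dot q,\dot x,\dot y)$ is at most
\begin{gather*}
 -(2\ell/\varepsilon-C)|\dot q|^2+2C|\dot q||\dot y|-\kappa|\dot y|^2
 +2Q(\dot x).
\end{gather*}
For small $\varepsilon$ this is negative definite on a space of dimension
$n+m+(d-m)=d+n$. This proves (3).
\end{proof}

From now on we fix such a family, with $d$ large compared with $m$, and a
stable framing $\tau$ of $\Sigma$.

\section{The framed bordism class of the critical sphere}\label{sec-transfer}

The following is the first substitute for the formula for the return map.

\begin{theorem}\label{bordism}
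We have $[S,\tau_L]=2[\Sigma,\tau]+\beta$ in $\pi_n^S$, where $2\beta=0$. If
$n\equiv3\bmod4$ and $\Sigma\in bP_{n+1}$, then $\beta=0$.
\end{theorem}

\begin{proof}
The ring $\pi^0(\Sigma_+)$ is $\Z\oplus\pi_n^S$, and products of elements of
the second summand vanish. The fiber of $Y$ has Euler characteristic $2$, so
$\tr(Y)=2+\beta$ for some $\beta\in\pi_n^S$. The contributions of $A_0$ and
$A_1$ cancel, and (A) gives the stated formula.

The section $A_0$ splits the fiberwise suspension spectrum of $Y_+$ as the sum
of the trivial spectrum $S^0$ and a spectrum $U$ with fiber $S^m$. Traces are
additive on direct sums, so the identity of $U$ has trace $1+\beta$. The dual
$U^\vee$ has the same trace, and $U\wedge U^\vee\simeq S^0$. Since traces are
multiplicative, $1=(1+\beta)^2=1+2\beta$.

The homology of the fibers forms trivial local systems, because $\Sigma$ is
simply connected. By (B), $\beta$ maps to zero in $K_n(\Z)$. If
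$\Sigma\in bP_{n+1}$, then $[\Sigma,\tau]$ lies in $\im J$. So does
$[S,\tau_L]$, and hence $\beta$. For $n\equiv3\bmod4$, the second part of (B)
now gives $\beta=0$.
\end{proof}

In particular $4[\Sigma,\tau]=2[S,\tau_L]\in\im J$. This proves part (1) of
Theorem~\ref{main}. It also completes the case $n\equiv1\bmod4$, where
$bP_{n+1}$ has order at most $2$.

\section{An involution of the fiber square}\label{sec-signature}

Now let $n=4k-1$. We need the signature of the framed bordisms provided by
Theorem~\ref{bordism}, and it is determined by the following identity.

\begin{theorem}\label{defect}
$\delta(S,\tau_L)=2\,\delta(\Sigma,\tau)$.
\end{theorem}

The plan is to extend several copies of the family $(Y,f)$ over a
$4k$-manifold. The critical locus of the extension bounds copies of $L$. The
involution that exchanges the factors of the fiber square takes $\Delta$ to
$-\Delta$, and this will force the signature of the critical locus to vanish.

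\begin{lemma}\label{torsion}
The group $\pi_{n-1}\Diff(F)$ is a torsion group.
\end{lemma}

\begin{proof}
Let $F'\subset\mathring F$ be a smaller disk bundle, and let $\mathcal G$ be
the gauge group of the underlying vector bundle over $S^m$. By isotopy
extension there are homotopy fibrations
\begin{gather*}
 \mathcal C(\partial F)\to\Diff(F)\to\Emb(F',\mathring F),\qquad
 \mathcal G\to\Emb(F',\mathring F)\to\Emb(S^m,\mathring F).
\end{gather*}
The manifold $\partial F$ is $(m-1)$-connected, so
$\pi_{n-1}\mathcal C(\partial F)$ is torsion by (D). The group
$\pi_{n-1}\mathcal G$ lies in an exact sequence between $\pi_{n-1+m}(O)$ and
$\pi_{n-1}(O)$. Both are finite, because their degrees are even. By general
position, $\pi_{n-1}\Emb(S^m,\mathring F)$ is the corresponding group of the
space of maps $S^m\to S^m$. This is a quotient of the finite group
$\pi_{n-1+m}(S^m)$.
\end{proof}

Choose $j>0$ such that $j\Sigma=0$ and such that $j$ annihilates the element of
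$\pi_{n-1}\Diff(F)$ that classifies $Y$. Form the boundary connected sum of $j$
copies of $\Sigma\times[0,1]$ along their upper ends, and close off the
resulting boundary component $j\Sigma$ by a disk. We obtain a $4k$-manifold
$P$, homotopy equivalent to a wedge of $n$-spheres, whose oriented boundary
consists of $j$ copies of $\Sigma$. By the choice of $j$, the $j$ copies of $Y$
extend to a smooth bundle $\cY\to P$.

Extend $f$ to a family of functions on $\cY$ that is a product over a collar of
$\partial P$ and is generic elsewhere. Its critical locus $\cL$ is a compact
$4k$-manifold, oriented as a zero set, and $\partial\cL$ consists of $j$ copies
of $L$. For two distinct points of $\cL$, having the same base point, the same
covector, and the same value of $f$ is a condition of codimension $8k+1$. By
multijet transversality and Theorem~\ref{family}\,(3), we may thus assume that
no chord over $P$ has $\Delta=0$.

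\begin{lemma}\label{signature}
The signature of $\cL$ is zero.
\end{lemma}

\begin{proof}
All homology groups have rational coefficients. Put $\mu=d+2k$. The fiber
square $Z=\cY\times_P\cY$ is an oriented manifold with corners, of dimension
$2\mu$. Let $T(x,y)=(y,x)$. The boundary of $Z$ has three parts: $\partial_0$
lies over $\partial P$, $\partial_-$ is the part where $f(y)=\ell^2$, and
$\partial_+=T(\partial_-)$. Note that $\Delta\le0$ on $\partial_-$ and
$\Delta\ge0$ on $\partial_+$.

We regard $\cL$ as a subset of the diagonal of $Z$. In local coordinates near
the diagonal,
\begin{gather*}
 \Delta=\langle G,w\rangle,\qquad w=x-y,\qquad
 G=\int_0^1d^vf\bigl(y+t(x-y)\bigr)\,dt.
\end{gather*}
By transversality, $(G,w)$ are coordinates normal to $\cL$. They identify its
normal bundle with $T^v\oplus T^v$, and $T$ acts by $(G,w)\mapsto(G,-w)$. Thus
$\cL$ is a nondegenerate critical manifold of $\Delta$, of index $d$. Its
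negative bundle $\nu=\{G=-w\}$ is isomorphic to $T^v$ and hence oriented, and
$T$ maps it to the positive bundle $\{G=w\}$. Since $\cL$ is oriented as the
zero set of $d^vf$, the orientation of $Z$ along $\cL$ agrees with the one
given by $\cL$, $\nu$, and $T(\nu)$, up to a sign that depends only on $d$.

Choose $\gamma>0$ so small that $\cL$ is the entire critical set of $\Delta$ in
$\{|\Delta|\le\gamma\}$, and that $f$ has no fiberwise critical values in
$[\ell^2-2\gamma,\ell^2]$. Consider the filtration
\begin{gather*}
 Z_0=\partial_-,\quad Z_1=\partial_-\cup\{\Delta\le-\gamma\},\quad
 Z_2=\{\Delta\le\gamma\},\quad Z_3=Z,
\end{gather*}
and put $\bar Z_i=Z_i\cup\partial_0$. On $\{|\Delta|\le\gamma\}$ there is a
downward gradient-like field for $\Delta$ that is tangent to $\partial_0$,
enters through $\partial_+$, and leaves through $\partial_-$. Near
$\partial_\pm$ one can take the vertical field
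$(-\nabla^vf(x),\nabla^vf(y))$. Morse theory and the Thom isomorphism give
\begin{gather*}
 H_\mu(Z_2,Z_1)\cong H_{2k}(\cL),\qquad
 H_\mu(\bar Z_2,\bar Z_1)\cong H_{2k}(\cL,\partial\cL).
\end{gather*}
As $\partial\cL$ consists of homotopy spheres, the natural map between these
two spaces is an isomorphism. We denote both by $H$. Lefschetz duality in
$\{|\Delta|\le\gamma\}$ gives a nondegenerate pairing
$(u,u')\mapsto u\cdot T_*u'$ between them. The classes $u$ and $T_*u'$ are
represented by negative and positive disk bundles over cycles in $\cL$. So, up
to an overall sign, this pairing is the intersection form of $\cL$.

We show that
\begin{gather*}
 K=\ker\bigl(H_\mu(Z_2,Z_1)\to H_{\mu-1}(Z_1,Z_0)\bigr)
\end{gather*}
is its own orthogonal complement in $H$. Lefschetz duality in
$\{\Delta\le-\gamma\}$, followed by $T$, identifies the dual of
$H_{\mu-1}(Z_1,Z_0)$ with $H_{\mu+1}(\bar Z_3,\bar Z_2)$. Under these dualities
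the connecting homomorphisms are adjoint up to sign. Hence
\begin{gather}\label{perp}
 K^\perp=\im\bigl(H_{\mu+1}(\bar Z_3,\bar Z_2)\to H\bigr).
\end{gather}

The pair $(Z_3,Z_0)$ is a bundle over $P$ with fiber
$(F\times F,F\times\partial F)$. The homology of this fiber lies in degrees
$d-m$, $d$, and $d+m$. The base is simply connected, with homology in degrees
$0$ and $n$ only. Since $0<2k<n<m$, we get $H_\mu(Z_3,Z_0)=0$. Now $K$ is the
image of $H_\mu(Z_2,Z_0)$, and $H_{\mu+1}(Z_3,Z_2)$ maps onto that group. Thus
\begin{gather}\label{kernel}
 K=\im\bigl(H_{\mu+1}(Z_3,Z_2)\to H\bigr).
\end{gather}

To compare \eqref{perp} and \eqref{kernel}, we use the exact sequence
\begin{gather*}
 H_{\mu+1}(Z_3,Z_2)\to H_{\mu+1}(\bar Z_3,\bar Z_2)
 \to H_\mu(\partial_0,\partial_0\cap Z_2).
\end{gather*}
The space $\partial_0$ consists of $j$ copies of $Y\times_\Sigma Y$. Its part
$\Delta\ge\gamma$ does not meet $\partial_-$, and the downward field points
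inwards along $\partial_+$. So the last group is computed by Morse theory from
the chords over $\Sigma$ with $\Delta>0$. Make a $C^2$-small perturbation of
$\Delta$ near these chords so that they become nondegenerate. By
Theorem~\ref{family}\,(3), all resulting critical points have index $d+1$ or at
least $d+n$. But $d+1<\mu<d+n$. Therefore the last group is zero, and
$K=K^\perp$. A nondegenerate symmetric form with such a subspace has signature
zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{defect}]
The stable tangent bundle of $\cL$, with its boundary framing $\tau_L$, is the
pullback of that of $P$ with its boundary framing $\tau$. The projection
$\cL\to P$ has degree $\chi(F)=2$. Both $\cL$ and $P$ have signature zero, so
\begin{gather*}
 j\,\delta(L,\tau_L)=\langle L_k(\cL,\tau_L),[\cL,\partial\cL]\rangle
 =2\,\langle L_k(P,\tau),[P,\partial P]\rangle=2j\,\delta(\Sigma,\tau).
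\end{gather*}
The contributions of $A_0$ and $A_1$ to $\delta(L,\tau_L)$ cancel.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $n=4k-1$. Put $e=1$ if $\Sigma\in bP_{4k}$, and $e=2$ otherwise. By
Theorem~\ref{bordism} there is a connected stably framed manifold $W$ whose
boundary consists of $2e$ copies of $(\Sigma,\tau)$ and $e$ copies of
$-(S,\tau_L)$. Its relative Pontryagin classes vanish, so by
Theorem~\ref{defect}
\begin{gather*}
 -\sign W=2e\,\delta(\Sigma,\tau)-e\,\delta(S,\tau_L)=0.
\end{gather*}
Join the boundary components by removing neighborhoods of arcs from $W$. This
does not change the signature. Since $S$ is a standard sphere, the new boundary
is the homotopy sphere $2e\,\Sigma$. It bounds a stably framed manifold of
signature zero, and hence $2e\,\Sigma=0$.
\end{proof}

We end with the two questions that the proof leaves open most visibly. The
factor $2$ in Theorems~\ref{bordism} and \ref{defect} is the Euler
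characteristic of $S^{n-1}$. It reflects the fact that a closed geodesic
through $p$ and $q$ joins these points in two ways. Reversing geodesics
exchanges the two, and we have not used this symmetry.

\begin{question}
Does the element of order $2$ in $\Theta_7$ carry a Besse metric, or an
$SC^p$-metric?
\end{question}

For even $n$ the Euler characteristic of $S^{n-1}$ is zero. Correspondingly,
the antipodal map preserves orientation and the return map of a wiedersehen
metric represents the standard sphere.

\begin{question}
Is there an exotic sphere of even dimension that has no Besse metric?
\end{question}

\end{document}
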